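# The fibration method over number fields: rank three, and arbitrarily many rational fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the fibration theorem for rational points over every number field, with no hypothesis on splitting fields, in two situations. Either all non-split fibres lie over rational points, apart from at most one over a quadratic point, or there is a single non-split fibre over a cubic point. This settles the fibration problem in rank at most three. The main input is a quantitative version, over number fields, of the uniformity of norm forms discovered by Browning and Matthiesen.

## 1. Introduction

Let $k$ be a number field of degree $d$. A smooth proper $k$-variety $X$ *satisfies (BM)* if $X(k)$ is dense in the Brauer–Manin set $X(\mathbf A_k)^{\mathrm{Br}}$. Colliot-Thélène conjectured this for all rationally connected $X$. The inductive step of the fibration method is the following question [HWW, Question 1.2].

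**Fibration problem.** Let $X$ be smooth, proper and irreducible. Let $f:X\to\mathbf P^1_k$ be dominant, with rationally connected geometric generic fibre. Suppose that $X_c$ satisfies (BM) for all but finitely many $c\in\mathbf P^1(k)$. Does $X$ satisfy (BM)?

A fibre is *split* if it contains a geometrically integral open subset. The *non-split locus* is the finite set of closed points with non-split fibre. Its degree is the *rank* of $f$.

### Previous results

* For $k=\mathbf Q$, Harpaz and Wittenberg [HW, Theorem 9.28] gave a positive answer when the non-split locus consists of rational points. They use Matthiesen's refinement [Ma] of the work of Browning and Matthiesen [BrM].
* For general $k$, Harari [Ha] treated rank at most $1$, and Harpaz, Wei and Wittenberg [HWW] treated rank at most $2$.
* In rank $3$, [HWW] requires that all non-split fibres, except possibly one over a rational point, split over quadratic extensions. Over $\mathbf Q$ it also treats a single cubic point whose fibre splits over a cyclic extension, or a non-abelian "almost abelian" one.
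* Theorems on prime values give further cases, with restrictions on the splitting fields or on the smooth fibres [HSW], [HWW, Theorem 1.4]. Kai [Ka] proved such a theorem for rational points over any $k$. Achenjang and Woo [AW] recently allowed one imaginary quadratic point when $k=\mathbf Q$. They note that their result does not directly give the analogue of the theorem of [HW].

### New results

Call a finite set $M$ of closed points of $\mathbf P^1_k$ *admissible* if one of the following holds:

* all its points are rational, with at most one exception, which has degree $2$;
* it consists of one point of degree $3$.

**Theorem 1.** *Over every number field, the fibration problem has a positive answer whenever the non-split locus is admissible. In particular it has a positive answer in rank at most $3$.*

The case of rational points is new for $k\ne\mathbf Q$. The cases with a quadratic or cubic point are new in this generality even over $\mathbf Q$. We do not treat two quadratic points, or a cubic point together with a rational one.

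Theorem 1 follows from an approximation theorem for the auxiliary varieties of [HW, HWW]. Let $M\subset\mathbf A^1_k$ be finite. For $m\in M$, let $a_m\in k(m)$ be its coordinate, let $b_m\in k(m)^*$, and let $L_m$ be an étale $k(m)$-algebra of degree $n_m\geq1$. Define $W\subset\mathbf A^2_k\times\prod_m R_{L_m/k}\mathbf A^1$ by
$$\lambda-a_m\mu=b_mN_{L_m/k(m)}(z_m)\qquad(m\in M),$$
together with the open conditions that $(\lambda,\mu)\neq(0,0)$ and that at most one geometric coordinate of each $z_m$ vanishes.

Let $\tau\in\mathbf R_{>0}$ act on $W(\mathbf A_k)$ trivially at the finite places, and by $(\lambda,\mu,z_m)\mapsto(\tau\lambda,\tau\mu,\tau^{1/n_m}z_m)$ at the infinite places.

**Theorem 2.** *If $M$ is admissible, then $\mathbf R_{>0}\cdot W(k)$ is dense in $W(\mathbf A_k)$. Consequently Conjecture $\mathrm F_+$ of [HWW] holds for $M$, for all choices of the remaining parameters.*

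**Corollary 3.** *Let $X$ be smooth, proper and irreducible, and let $f:X\to\mathbf P^1_k$ have admissible non-split locus. If the generic fibre is birational to a homogeneous space of a connected linear group with connected geometric stabilisers, then $X$ satisfies (BM).*

*In particular, (BM) holds for smooth proper models of $N_{E/k}(x)=P(t)$, where $E/k$ is any finite extension and $P$ is a product of linear polynomials and a power of one quadratic polynomial.*

Combining Theorem 1 with a recent theorem of Demeio gives an application to Galois theory.

**Corollary 4.** *For every finite group $G$ there is a number field $k_G$ with the following property. Every finite group that maps onto $G$ with solvable kernel is a Galois group over every number field containing $k_G$.*

### Method

The key idea of [BrM] is that a nilsequence composed with a norm form is again a nilsequence, and is equidistributed if the original one is. This makes the representation function of an arbitrary norm form Gowers uniform. In §3 we prove this for relative norms, saving more than any power of a logarithm. The use of rough numbers as a model follows [TT], [Le] and [Ka].

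To reach a non-rational point we factor one norm variable, as in [BH]. At a quadratic point, one factor is taken of polylogarithmic size. Cauchy–Schwarz then removes the quadratic condition and doubles the linear ones; compare [FH] and [GS]. At a cubic point, we use the point–line incidence structure exploited by Heath-Brown [HB].

## 2. Conventions and quoted results

For an étale $\mathbf Q$-algebra $E$ and a finite set $S$ of primes, put $E_{\mathbf R}=E\otimes\mathbf R$, $E_S=\prod_{p\in S}E\otimes\mathbf Q_p$ and $\mathcal O_{E,S}=\prod_{p\in S}\mathcal O_E\otimes\mathbf Z_p$. We write $|x|$ for the largest absolute value of a conjugate of $x$. Boxes and volumes refer to a fixed $\mathbf Z$-basis of $\mathcal O_E$. The symbol $\mathbb E$ denotes an average.

If $E$ is a field of degree $D$, distinct elements of a nonzero ideal $\mathfrak b$ are $\gg(\mathrm N\mathfrak b)^{1/D}$ apart. Hence
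$$\#\{0\ne x\in\mathfrak b:|x|\le Y\}\ll Y^D/\mathrm N\mathfrak b.\tag{1}$$

Let $T\to\infty$ and put $Q=Q(T)=\exp((\log T)^{1/4})$. A quantity depending on $T$ is

* *tame* if it is at most $\exp((\log\log T)^C)$ for some constant $C$;
* *negligible* if it is $O_C(\exp(-(\log\log T)^C))$ for every $C$;
* *substantial* if the reciprocal of its absolute value is tame.

Thus $1/Q$ is negligible. A quantity that is not negligible is substantial along a sequence of $T$, and we pass to such sequences without comment. A *cell* is the intersection of a box with a residue class to a tame modulus.

### Gowers norms

For real functions on $\mathbf Z^D$ supported on $|y|\ll T$, put
$$\|f\|_p^p=T^{-D}\sum_y|f(y)|^p,\qquad \langle(f_\sigma)\rangle=T^{-D(s+1)}\sum_{y,h_1,\dots,h_s}\ \prod_{\sigma\in\{0,1\}^s}f_\sigma(y+\sigma\cdot h),$$
and $\|f\|_{U^s}^{2^s}=\langle(f,\dots,f)\rangle$. We use the standard inequalities
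$$|\langle(f_\sigma)\rangle|\le\prod_\sigma\|f_\sigma\|_{U^s},\qquad\|f\|_{U^s}\ll\|f\|_{2^s},\qquad\sup|\hat f|\ll T^D\|f\|_{U^2}.$$

### Nilsequences

Definitions are as in [Le, §2]. A nilsequence $F(g(y)\Gamma)$ on $G/\Gamma$ is *tame* if its degree is $O(1)$, its dimension is $(\log\log T)^{O(1)}$, and its complexity and Lipschitz norm are tame. We write $(G_i)$ for the filtration and $(G_{(i)})$ for the lower central series. We quote three results.

**(I) Inverse theorem** [LSS, Theorem 1.2]. *Fix $s\ge2$. If $\sup|f|$ is tame and $\|f\|_{U^s}$ is substantial, then $T^{-D}\sum f\psi$ is substantial for some real tame nilsequence $\psi$.*

The reference treats $D=1$. For general $D$, use the map $y\mapsto\sum y_iY^{i-1}$, where the integer $Y$ is a large constant times $T$. It preserves and reflects parallelepipeds in the support, and nilsequences pull back along it.

**(E) Equidistribution** [Le, main theorem, §1.2]. *Let $F(g(u)\Gamma)$ be tame, with $G$ of step $t$. Suppose that $F$ has a nonzero $G_{(t)}$-frequency $\xi$ of tame size. Suppose that the average over $[Y_1]\times\dots\times[Y_l]$ is substantial, where all $Y_i\ge T^c$ and $l$, $c>0$ are fixed. Then there are at most $\dim G$ horizontal characters $\eta_i$ of tame size such that*

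* *each smoothness norm $\|\eta_i\circ g\|_{C^\infty[Y_1,\dots,Y_l]}$ is tame;*
* *$\xi$ vanishes on $G'_{(t)}$, where $G'=\bigcap\ker\eta_i$.*

**(M) Mal'cev calculus** [Le, Appendices A and B]. The following operations lose only a power $(\dim G)^{O(1)}$ in the parameters, so they preserve tameness:

* expansion into vertical frequencies, up to an error $1/\Theta$ with $\Theta$ tame;
* passage to subgroups and quotients of tame rationality;
* translation of $F$ by an element with tame coordinates.

Moreover, a polynomial sequence with rational coefficients of tame denominator has tame period modulo $\Gamma$.

### The sieve

**Lemma 5.** *Fix $l$ and $\kappa,c>0$. Let $P\in\mathbf Z[x_1,\dots,x_l]$, and let $h(e)$ be the proportion of $x\bmod e$ with $e\mid P(x)$. Let $\mathcal P$ be a set of primes $p\le Q$ with $h(p)\le\min(\kappa/p,1/2)$. Let $\chi(x)$ indicate that $P(x)$ has no prime factor in $\mathcal P$. For every box $I$ with sides at least $T^c$, uniformly in $P$,*
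$$\mathbb E_I\,\chi=(1+O(1/Q))\prod_{p\in\mathcal P}(1-h(p))\gg(\log T)^{-\kappa}.$$
*There are also weights $|\lambda_e|\le1$, supported on squarefree $e\le\exp(\sqrt{\log T})$ composed of primes of $\mathcal P$, such that*
$$\mathbb E_{x\in I}\Big|\chi(x)-\sum_{e\mid P(x)}\lambda_e\Big|\ll1/Q.$$

*Proof.* Apply the fundamental lemma [IK, Lemma 6.3] at level $\exp(\sqrt{\log T})$, and let $\lambda_e$ be the upper bound weights. The upper and lower main terms both have relative error $O(1/Q)$. The proportion of $x\in I$ with $e\mid P(x)$ is $h(e)+O(eT^{-c})$, so the remainders total $O(T^{-c/2})$. ∎

## 3. Norm forms are Gowers uniform

Let $K/k$ be a finite extension and put $D=[K:\mathbf Q]$. Let $L$ be an étale $K$-algebra of degree $n$, and write $N=N_{L/K}$. Let $S$ contain the primes that ramify in $L$ and all primes up to $2nD$.

A *datum* $(\Omega,\omega)$ for $L/K$ consists of

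* a coset $\Omega\subset\mathcal O_{L,S}$ of a compact open subgroup of $L_S^*$;
* a nonzero smooth function $\omega\ge0$ with compact support in $L_{\mathbf R}^*$.

The norm is a submersion on $L_{\mathbf R}^*$. So it pushes $\omega(x)\,dx$ forward to $\omega^\sharp(y)\,dy$, where $\omega^\sharp$ is smooth, compactly supported, and positive on $N(\{\omega>0\})$. The norm is also open on $L_S^*$. Thus $(N\Omega,\omega^\sharp)$ is a datum for $K/K$.

An integral element is *rough* if its norm to $\mathbf Q$ has no prime factor $p\le Q$ outside $S$. Let $\nu_L$ be the indicator of the rough elements of $\mathcal O_L\cap\Omega$, scaled to have mean $1$. Define $\nu_K$ similarly, using $N\Omega$. The scaling factors lie between $1$ and $(\log T)^{O(1)}$.

With $Y=T^{1/n}$, define functions on $\mathcal O_K$ *at scale $T$* by
$$R(y)=\sum_{Nx=y}\omega(x/Y)\nu_L(x),\qquad R^\sharp(y)=\omega^\sharp(y/T)\nu_K(y).$$
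Note that $R^\sharp$ is itself the function $R$ of the datum $(N\Omega,\omega^\sharp)$.

If $Nx=y$, then $x$ divides $y$. An ideal has $O(1)$ generators in any dilate of a fixed compact set of invertible elements. The usual moment bounds for the divisor function on ideals therefore give
$$\|R\|_p,\ \|R^\sharp\|_p\ll_p(\log T)^{O_p(1)}.\tag{2}$$

**Proposition 6.** *For each fixed $s\ge2$, the norm $\|R-R^\sharp\|_{U^s}$ is negligible.*

We need three lemmas.

**Lemma 7.** *For every cell $\mathcal C$, the quantity $T^{-D}\sum_{\mathcal C}(R-R^\sharp)$ is negligible. Also $\|R\|_1\asymp1$.*

*Proof.* Let $\mathcal C=\mathcal B\cap(y_0+q\mathcal O_K)$. After splitting $\mathcal C$, we may assume that every prime of $S$ divides $q$, and that $\Omega$ and $N\Omega$ are unions of classes modulo $q$.

Let $\pi_L$ be the invariant probability measure on $\Omega\times\prod_{p\notin S}(\mathcal O_L\otimes\mathbf Z_p)^*$, and define $\pi_K$ similarly. Unramified local norms are surjective on units, so $N_*\pi_L=\pi_K$.

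Let $\Theta$ be any tame parameter, and cut $L_{\mathbf R}$ into cubes $I$ of side $Y/\Theta$. Since $q\le Q$, Lemma 5 gives
$$\sum_{x\in I,\ x\equiv x_0\ (q)}\nu_L(x)=(1+O(1/Q))\operatorname{vol}(I)\,\pi_L(x_0\bmod q).$$
On each cube, $\omega(x/Y)$ varies by $O(1/\Theta)$. As $N$ is a submersion, the cubes meeting both $Y\operatorname{supp}\omega$ and $N^{-1}(\partial\mathcal B)$ have total volume $O(T^D/\Theta)$. Summing over cubes, and over classes with $Nx_0\equiv y_0$, gives
$$T^{-D}\sum_{\mathcal C}R=\pi_K(y_0\bmod q)\int_{\mathcal B/T}\omega^\sharp+O(1/\Theta).$$
The same formula holds for $R^\sharp$. Since $\Theta$ is arbitrary, both claims follow. ∎

A real polynomial is *major arc at scale $Y$* if there is a tame $\Theta$ such that each coefficient of degree $i\ge1$ is within $\Theta Y^{-i}$ of a rational number with denominator at most $\Theta$.

**Lemma 8.** *Let $\psi=F(g(\cdot)\Gamma)$ be a tame nilsequence on $\mathcal O_K$, with $G$ of step $t$. Suppose that $F$ has a $G_{(t)}$-frequency $\xi$ of tame size, and that $T^{-D}\sum_{\mathcal C}R\psi$ is substantial for some cell $\mathcal C$.*

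*Then there are at most $\dim G$ horizontal characters $\eta_i$ of tame size such that each $\eta_i\circ g$ is major arc at scale $T$, and $\xi$ vanishes on $G'_{(t)}$ for $G'=\bigcap\ker\eta_i$.*

*Proof.* If $\xi=0$, take no characters. Otherwise, note that $g\circ N$ is a polynomial sequence for the filtration $(G_{\lceil i/n\rceil})_i$. So $\psi\circ N$ is a tame nilsequence on $\mathcal O_L$.

Decompose the sum as in Lemma 7, with $\Theta$ tame and sufficiently large. We find a cube $I$ of side $Y/\Theta$ within $|x|\ll Y$, and a class $x_0\bmod q$, on which $1_{\rm rough}(x)\psi(Nx)$ has substantial average.

Insert the weights of Lemma 5 for $P=N_{L/\mathbf Q}$ and the primes not dividing $q$. Here $h(p)\le nD/p$, so
$$\sum_eh(e)\ll(\log T)^{nD},\qquad h(e)\ll e^{-1/2}.$$
We obtain a set $\mathcal E$ of moduli with $\sum_{e\in\mathcal E}h(e)$ substantial, and with the following property. For each $e\in\mathcal E$, the function $\psi\circ N$ has substantial average, uniformly in $e$, on the intersection of $I$ with some class modulo $qe$.

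Parametrise this intersection by $x=x_e+qeu$. Here $|x_e|\ll Y$, and $u$ runs over a box with sides $\asymp Y/(\Theta qe)$. Apply (E) in the variable $u$. The number of possible tuples $(\eta_i)$ is tame. After shrinking $\mathcal E$, we may assume that the tuple is independent of $e$.

Put $\phi=\eta_i\circ g$, and let $\kappa=O(1)$ bound the degree of $\phi\circ N$. By the smoothness bound, $\phi(N(x_e+qeu))$ is a sum of three terms:

* a constant;
* a polynomial with coefficients in $\frac1{\kappa!}\mathbf Z$;
* a polynomial whose coefficients of degree $a$ are at most a tame multiple of $(qe/Y)^a$.

Substitute $u=(x-x_e)/qe$. Each coefficient of $\phi\circ N$ of degree $a\geq1$ is then within a tame multiple of $Y^{-a}$ of a rational number with denominator dividing $\kappa!(qe)^\kappa$.

These denominators are $Y^{o(1)}$, so the rational number does not depend on $e$. Its denominator therefore divides $\kappa!(qe_0)^\kappa$, where $e_0=\gcd\mathcal E$. Since
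$$\sum_{e\in\mathcal E}h(e)\ll e_0^{-1/2}(\log T)^{nD},$$
the number $e_0$ is tame. Thus $\phi\circ N$ is major arc at scale $Y$.

Finally, $N$ is dominant and homogeneous of degree $n$. Composition with $N$ is therefore an injective $\mathbf Q$-linear map from forms of degree $a$ to forms of degree $an$. Applying a fixed rational left inverse shows that $\phi$ is major arc at scale $Y^n=T$. ∎

**Lemma 9.** *For every tame nilsequence $\psi$ and every cell $\mathcal C$, the quantity $T^{-D}\sum_{\mathcal C}(R-R^\sharp)\psi$ is negligible.*

*Proof.* We induct on the step $t$. The case $t=0$ is Lemma 7.

Suppose that the quantity is substantial. By (M), we may assume that $g(0)=1$ and that $F$ has a vertical frequency $\xi$ of tame size. One of $R$ and $R^\sharp$ satisfies the hypothesis of Lemma 8. Let $\eta=(\eta_i)$ and $G'$ be given by that lemma. We regard $\eta$ also as a linear map on $\log G$.

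Write $\log g(y)=\sum_{\mathbf j\ne0}y^{\mathbf j}g_{\mathbf j}$ with $g_{\mathbf j}\in\log G_{|\mathbf j|}$. The vector $\eta(g_{\mathbf j})$ is within a tame multiple of $T^{-|\mathbf j|}$ of a rational vector $r_{\mathbf j}$ of tame denominator. The space $\eta(G_{|\mathbf j|})$ is defined by integer equations of tame size, so it contains $r_{\mathbf j}$.

Using a rational right inverse of tame height, lift $r_{\mathbf j}$ and $\eta(g_{\mathbf j})-r_{\mathbf j}$ to elements $\gamma_{\mathbf j}$ and $\varepsilon_{\mathbf j}$ of $\log G_{|\mathbf j|}$. Put
$$\gamma(y)=\exp\sum y^{\mathbf j}\gamma_{\mathbf j},\qquad\varepsilon(y)=\exp\sum y^{\mathbf j}\varepsilon_{\mathbf j},\qquad g'=\varepsilon^{-1}g\gamma^{-1}.$$
Then $g'$ is a polynomial sequence in the normal subgroup $G'$.

Let $\Theta$ be any tame parameter. Split the part of $\mathcal C$ with $|y|\ll T$ into a tame number of cells, on each of which $\gamma(y)\Gamma=\gamma_0\Gamma$ is constant and $\varepsilon(y)$ is nearly a constant $\varepsilon_0$. We can arrange that $\gamma_0$ and $\varepsilon_0$ have tame coordinates and that
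$$\psi(y)=F\big(\varepsilon_0\gamma_0\cdot\gamma_0^{-1}g'(y)\gamma_0\,\Gamma\big)+O(1/\Theta).$$

The function $x\mapsto F(\varepsilon_0\gamma_0x\Gamma)$ on $G'$ is invariant under the central subgroup $G'_{(t)}$, because $\xi$ vanishes there. By (M), the main term is a tame nilsequence on a quotient of step less than $t$. Its contribution is negligible by induction. The error contributes $O(1/\Theta)$. Taking $\Theta$ large gives a contradiction. ∎

*Proof of Proposition 6.* Put $f=R-R^\sharp$, supported in a box $\mathcal B$ of side $\asymp T$. We have no tame pointwise bound for $f$. So we apply (I) to dual functions, a device from [TT].

Suppose that $\langle(f_\sigma)\rangle$ is substantial, where each $f_\sigma$ is supported in $\mathcal B$ and $\|f_\sigma\|_{2^s}$ is tame. Define
$$\mathcal D(y)=1_{\mathcal B}(y)\,T^{-Ds}\sum_h\prod_{\sigma\ne0}f_\sigma(y+\sigma\cdot h).$$
Hölder's inequality shows that $\sup|\mathcal D|$ is tame. Since $T^{-D}\sum f_0\mathcal D$ is substantial, so is $\|\mathcal D\|_2^2$. The latter is the Gowers inner product with $f_0$ replaced by $\mathcal D$, so $\|\mathcal D\|_{U^s}$ is substantial.

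By (I), $\mathcal D$ has substantial correlation with a real tame nilsequence $\psi$. Equivalently, the inner product remains substantial when $f_0$ is replaced by $1_{\mathcal B}\psi$. By symmetry the same argument applies at any vertex $\sigma$.

Now suppose that $\|f\|_{U^s}$ is substantial. Using (2), make this replacement successively at every vertex $\sigma\ne0$, and then fix a suitable $h$. We find that $f$ has substantial correlation, on a box, with a product of $2^s-1$ shifted tame nilsequences. This product is a tame nilsequence, contradicting Lemma 9. ∎

Call $y\in\mathcal O_K$ *good* if $N_{K/k}y$ has valuation at most $1$ at every prime of $k$ outside $S$.

**Corollary 10.** *Fix $s\geq2$ and $j\ge1$. There is a constant $C_0$ with the following property. If $Z\ge(\log T)^{C_0}$ is tame and $\rho=R\cdot1_{\rm good}\cdot1_{R\le Z}$, then for large $T$*
$$0\le\rho,R^\sharp\le Z,\qquad\|R-\rho\|_1\le Z^{-j},\qquad\|\rho-R^\sharp\|_{U^s}\le Z^{-j}.$$
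*In particular, the support of $R$ contains $\gg T^D(\log T)^{-O(1)}$ good elements.*

*Proof.* Let $y$ be rough but not good. Then $\mathfrak p^2\mid N_{K/k}y$ for some prime $\mathfrak p$ with $\mathrm N\mathfrak p>Q$. So $y$ lies in one of $O(1)$ ideals that divide $\mathfrak p^2\mathcal O_K$ and have norm at least $(\mathrm N\mathfrak p)^2$. By (1), the support of $R$ contains $O(T^D/Q)$ such elements. By (2) and Cauchy–Schwarz, their contribution to each fixed $L^p$ norm is negligible.

Higher moments in (2) give $\|R\,1_{R>Z}\|_p\le Z^{-j-1}(\log T)^{O_{j,p}(1)}$. Now use Proposition 6. The last assertion follows from $\|\rho\|_1\gg1$, on taking $Z=(\log T)^{C_0}$. ∎

## 4. Setting up the proof of Theorem 2

Adjoining to $M$ a point of degree at most $2$, with $L_m=k(m)$ and $b_m=1$, does not change $W$. So we may assume that $M=\{m_0,\dots,m_r\}$ with $m_1,\dots,m_r$ rational, and that one of the following holds:

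* **(Q)** $m_0$ is quadratic and $r\ge1$;
* **(C)** $m_0$ is cubic and $r=0$.

Put $K=k(m_0)$, $L=L_{m_0}$ and $D=[K:\mathbf Q]$. Write $N$ for the norm at $m_0$, of degree $n$, and $N_i$ for the norm at $m_i$. In the variable $y=b_{m_0}^{-1}(\lambda-a_{m_0}\mu)\in K$, the equations become
$$\text{(Q)}\quad y=Nz_0,\quad\ell_i(y)=N_iz_i\ \ (1\le i\le r);\qquad\qquad\text{(C)}\quad y=Nz_0,\quad\ell_0(y)=0.$$
Here $\ell_i(y)=\operatorname{Tr}_{K/k}(c_iy)$ with $c_i\in K^*$. In case (Q), the $c_i$ are pairwise non-proportional over $k$.

Let $\mathcal U\subset W(\mathbf A_k)$ be open and nonempty. For every large finite set $S$ of rational primes, it contains a nonempty open product
$$\mathcal U_\infty\times\mathcal U_S\times\prod_{v\text{ finite},\ v\nmid S}\mathcal W(\mathcal O_v).$$
Here $\mathcal W$ is the model defined by the same equations and open conditions.

Enlarge $S$ so that outside it all our algebras are unramified, the $b_m$ and $c_i$ are units, and $a_{m_0}$ generates $\mathcal O_K$ locally over $\mathcal O_k$. Include also all primes below a constant depending on $r$ and the degrees. This ensures $h(p)\le1/2$ in each use of Lemma 5.

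The map $W\to\mathbf A^2$ is smooth. We can therefore choose points $(z_{i,\infty})\in\mathcal U_\infty$ and $(z_{i,S})\in\mathcal U_S$ with every $z_i$ invertible. Multiply the $z_i$ by suitable positive integers composed of primes of $S$, adjusting $y$ and the $c_i$ accordingly. We may then assume that every $z_{i,S}$ is integral and that $\ell_i(\mathcal O_K)\subset\mathcal O_k$.

Suppose that an integral solution has $y$ good, and $\ell_i(y)$ good for $i\geq1$. Then it lies in $\mathcal W(\mathcal O_v)$ for all $v\nmid S$. Indeed, the norm of $z_i$ to $k$ has valuation at most $1$, so at most one geometric coordinate of $z_i$ vanishes modulo $v$. Also $v$ does not divide $y$, since $[K:k]\ge2$, so $(\lambda,\mu)\not\equiv(0,0)$.

**Choice of data.** Choose the following data, in this order:

1. for $i\ge1$, a datum $(\Omega_i,\omega_i)$ for $L_{m_i}/k$ with $z_{i,S}\in\Omega_i$ and $\omega_i(z_{i,\infty})>0$;
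2. a datum $(\Omega_0,\omega_0)$ for $L/K$ with $\Omega_0=z_{0,S}U$ and $\omega_0(z_{0,\infty})>0$, where $U$ is a compact open subgroup;
3. a datum $(U,\omega')$ for $L/K$ with $\omega'(1)>0$.

Put $\mathcal K=\operatorname{supp}\omega'\cdot\operatorname{supp}\omega_0$. By continuity, sufficiently small choices have the following properties.

**(a)** Solutions with all $z_i\in\Omega_i$ lie in $\mathcal U_S$. Solutions over $k_{\mathbf R}$ with $z_0\in\mathcal K$ and $z_i\in\operatorname{supp}\omega_i$ for $i\ge1$ lie in $\mathcal U_\infty$.

**(b)** For $i\ge1$, we have $\ell_i(N\Omega_0)\subset N_i\Omega_i$, and $\omega_i^\sharp>0$ on $\ell_i(N\mathcal K)$.

**(c)** We have $\omega_0^\sharp(N(z_{0,\infty}/z'))>0$ for every $z'\in\operatorname{supp}\omega'$.

We use scales $A$, $B$ and $T=AB$, all tending to infinity, with $\log T\asymp\log B$. Put $Z=(\log B)^C$. The integer $j$ in Corollary 10 will depend only on $r$ and $d$. The constant $C$ is chosen large afterwards.

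Let $R_0,R_0^\sharp,\rho_0$ belong to $(\Omega_0,\omega_0)$ at scale $B$. For $i\ge1$, let $R_i^\sharp,\rho_i$ belong to $(\Omega_i,\omega_i)$ at scale $T$. Let $\mathcal A$ be the set of good elements in the support of the function $R$ belonging to $(U,\omega')$ at scale $A$. By Corollary 10,
$$|\mathcal A|\gg A^D(\log A)^{-O(1)}.\tag{3}$$

Each $\alpha\in\mathcal A$ is a unit at $S$, is divisible by no prime of $k$, and has all conjugates of size $\asymp A$. So if the ratio of two elements of $\mathcal A$ lies in $k$, it is a unit of bounded size. Hence
$$\text{every $k$-line through $0$ in $K$ contains $O(1)$ elements of }\mathcal A.\tag{4}$$

**Goal.** *It suffices to find $\alpha\in\mathcal A$ and $\beta$ with $\rho_0(\beta)>0$, having coprime norms to $\mathbf Q$, such that*

* *in case (Q), $\rho_i(\ell_i(\alpha\beta))>0$ for all $i\ge1$;*
* *in case (C), $\ell_0(\alpha\beta)=0$.*

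Indeed, write $\alpha=Nz'$, $\beta=Nz''$ and $\ell_i(\alpha\beta)=N_iz_i$, using representations counted by the respective functions. Put $z_0=z'z''$. Then $y=\alpha\beta$ is good. By (a), the resulting point $w\in W(k)$ satisfies $T^{-1}\cdot w\in\mathcal U$.

## 5. The quadratic case

Here $D=2d$. Take $A=Z^{2r+6}$ and $s=2r$. The norm of $\alpha\in\mathcal A$ is prime to $S$ and smaller than $Q(B)$. Since $\beta$ is rough, coprimality is automatic.

**Lemma 11.** *Let $\phi_1,\dots,\phi_s:\mathcal O_K\to\mathcal O_k$ be pairwise non-proportional $\mathcal O_k$-linear forms with coefficients $O(A)$. Let $f_i:\mathcal O_k\to[-1,1]$ be supported on $|y|\ll T$. Let $I$ be a box centred at $0$ with sides $\asymp B$. Then*
$$\Big|\mathbb E_{\beta\in I}\prod_if_i(\phi_i(\beta))\Big|\ll(A\log T)^{2d}\|f_1\|_{U^s}.$$

*Proof.* Reduce modulo a rational prime $\varpi\asymp T$ that is large enough to prevent wrap-around. Renormalising the average costs $O(A^{2d})$. Expanding $1_I$ in additive characters costs $O((\log T)^{2d})$.

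The image of each pair $(\phi_1,\phi_i)$ in $\mathcal O_k^2$ has index $O(A^{2d})<\varpi$. So each pair is bijective modulo $\varpi$. In particular, an additive character of $\beta$ can be absorbed by modulating $f_1$ and $f_2$.

Replace $\beta$ by $\beta+\beta_2+\dots+\beta_s$, with $\beta_i$ uniform in $\ker\phi_i$ modulo $\varpi$. The $i$th factor does not depend on $\beta_i$, and $\phi_1(\beta_i)$ is uniform in $\mathcal O_k/\varpi$. Applying Cauchy–Schwarz $s-1$ times bounds the average by the $U^{s-1}$ norm of the modulated $f_1$. This is at most its $U^s$ norm, which is unchanged by modulation. ∎

Put
$$\Sigma=\mathbb E_{\alpha\in\mathcal A}\,B^{-D}\sum_\beta\rho_0(\beta)\prod_{i=1}^r\rho_i(\ell_i(\alpha\beta)).$$
Let $\Sigma^\sharp$ be the same expression with $R_i^\sharp$ in place of $\rho_i$ for $i\ge1$. We must show that $\Sigma>0$.

**The error.** The difference $\Sigma-\Sigma^\sharp$ is a sum of $r$ terms
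$$\mathbb E_\alpha\,B^{-D}\sum_\beta\rho_0(\beta)\prod_if_i(\ell_i(\alpha\beta)).$$
In each term, $|f_i|\le Z$ for all $i$, and one $f_i$ has $U^s$ norm at most $Z^{-j}$. Let $I$ be a box containing the support of $\rho_0$. By Cauchy–Schwarz in $\beta$, the square of such a term is
$$\ll Z^2\,\mathbb E_{\alpha,\alpha'\in\mathcal A}\,\mathbb E_{\beta\in I}\prod_if_i(\ell_i(\alpha\beta))\,f_i(\ell_i(\alpha'\beta)).$$

The $2r$ forms in $\beta$ are pairwise non-proportional unless $c_i\alpha\in k\,c_{i'}\alpha'$ for some $i,i'$. By (3) and (4), this happens for a proportion $O(1/A)$ of the pairs. For the other pairs use Lemma 11. The square is therefore
$$\ll Z^{2r+2}\big(A^{-1}+(A\log T)^{2d}Z^{-j}\big)\ll Z^{-4},$$
once $j$ is large in terms of $r$ and $d$. Thus $\Sigma-\Sigma^\sharp\ll Z^{-2}$.

**The main term.** Replacing $\rho_0$ by $R_0$ changes $\Sigma^\sharp$ by $O(Z^{r-j})$. Fix $\alpha$, and expand $R_0$ as a sum over $x\in\mathcal O_L$.

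Restrict $x$ to a cube of side $\asymp B^{1/n}$ on which $\omega_0(x/B^{1/n})\gg1$. Restrict it also to a fixed residue class contained in $\Omega_0$, with modulus composed of primes of $S$. By (b), the summand is $\gg1$ whenever
$$P_\alpha(x)=N_{k/\mathbf Q}\Big(N_{L/k}(x)\prod_{i=1}^r\ell_i(\alpha Nx)\Big)$$
has no prime factor $p\le Q(T)$ outside $S$.

Let $\mathfrak p$ be a prime of $k$ outside $S$. In geometric coordinates modulo $\mathfrak p$,
$$\ell_i(\alpha Nx)=\gamma_1x_1\cdots x_n+\gamma_2x_{n+1}\cdots x_{2n},$$
where $\gamma_1,\gamma_2$ are the two images of $c_i\alpha$. They are not both zero, because $\mathfrak p\nmid\alpha$. The expression inside $N_{k/\mathbf Q}$ is thus a nonzero polynomial of degree $(r+2)n$ modulo $\mathfrak p$.

It follows that $h(p)\le\kappa/p$ with $\kappa=(r+2)nd$, uniformly in $\alpha$. Lemma 5 gives $\Sigma^\sharp\gg(\log T)^{-\kappa}$ when $C$ is large. This exceeds the error $O(Z^{-2})$. Hence $\Sigma>0$, and the goal is reached in case (Q).

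## 6. The cubic case

Here $D=3d$. We first show that a function with small Fourier coefficients has small average on most planes.

**Lemma 12.** *There is $c_1>0$ with the following property. Let $H$ be large, $2\le J\le H^{c_1}$ and $J^{-c_1}\le\delta\le1/2$. Let $f:\mathcal O_K\to[-1,1]$ be supported on $|\beta|\le HJ$, with $\sup|\hat f|\le\epsilon(HJ)^D$. Then*
$$\mathbb E_{\substack{h_1,h_2\in\mathcal O_K\\|h_1|,|h_2|\le H}}\Big|\mathbb E_{\substack{u,v\in\mathcal O_k\\|u|,|v|\le J}}f(uh_1+vh_2)\Big|^2\ll\delta+\delta^{-O(1)}\epsilon^2.$$
*The exponent depends only on $d$.*

*Proof.* The dual group of $\mathcal O_K$ is the $\mathcal O_K$-module $\mathbb T=K_{\mathbf R}/\mathcal O_K^\vee$, where $\mathcal O_K^\vee$ is the inverse different. Give it probability measure, and let $\|\theta\|$ be the distance from $\theta$ to $0$.

Call $(u,v)$ *regular* if $|N_{k/\mathbf Q}u|\ge(\delta J)^d$ and the ideal $(u,v)$ has norm at most $1/\delta$. If the first condition fails, some conjugate of $u$ is smaller than $\delta J$. This has probability $O(\delta)$. By (1), the second condition fails with probability
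$$\ll J^{-1}+\sum_{\mathrm N\mathfrak d>1/\delta}(\mathrm N\mathfrak d)^{-2}\ll\delta.$$
We discard the irregular pairs, at a cost of $O(\delta)$.

Majorise the ranges of $h_1$ and $h_2$ using a nonnegative Schwartz function whose Fourier transform is supported in the unit ball. Expand the square, and apply Fourier inversion and Poisson summation. The remaining mean square is
$$\ll\mathbb E_{(u,v),(u',v')\text{ regular}}\iint|\hat f(\theta)\hat f(\theta')|\ 1\big[\|u\theta+u'\theta'\|,\ \|v\theta+v'\theta'\|\le1/H\big]\,d\theta\,d\theta'.$$
By symmetry and the arithmetic–geometric mean inequality, we may replace $|\hat f(\theta)\hat f(\theta')|$ by $|\hat f(\theta)|^2$.

The two conditions imply
$$\|(uv'-u'v)\theta\|\le2J/H.\tag{5}$$
For fixed $\theta$, they also confine $\theta'$ to a translate of
$$V=\{\zeta\in\mathbb T:\|u'\zeta\|,\ \|v'\zeta\|\le2/H\}.$$

We bound the measure of $V$. Let $g\le1/\delta$ be the norm of the ideal $(u',v')$, and write $g=au'+bv'$. Reducing $b$ modulo $N_{k/\mathbf Q}u'$, we may take $|a|,|b|\le J^{O(1)}$. For $\zeta\in V$, the point $g\zeta$ then has a lift $\tilde\zeta\in K_{\mathbf R}$ of size at most $J^{O(1)}/H$.

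If $c_1$ is small, $u'\tilde\zeta$ is the smallest lift of $gu'\zeta$. So $|u'\tilde\zeta|\le2g/H$. Since multiplication by $g$ preserves the measure on $\mathbb T$,
$$\operatorname{meas}V\ll\frac{(g/H)^D}{|N_{K/\mathbf Q}u'|}\le\delta^{-2D}(HJ)^{-D}.$$

Let $\pi(\theta)$ be the probability of (5), over all $u,v,u',v'$ of size at most $J$. It remains to estimate
$$\delta^{-2D}(HJ)^{-D}\int|\hat f(\theta)|^2\pi(\theta)\,d\theta.\tag{6}$$
Put $\eta=\delta^{2D+1}$. By Parseval's identity, the $\theta$ with $\pi(\theta)\le\eta$ contribute $O(\delta)$.

Suppose that $\pi(\theta)>\eta$. Split the ranges of $u$ and $v'$ into cosets of $\mathbf Z$. We find $u,v,u',v'$ such that
$$\big\|\big((u+t_1)(v'+t_2)-u'v\big)\theta\big\|\le2J/H$$
for $\gg\eta J^2$ pairs of rational integers $|t_1|,|t_2|\le2J$.

We use Vinogradov's lemma [GT, Lemma 3.2], applied in each coordinate. It says the following. Suppose that $t\vartheta$ lies in a ball of radius $\varrho$ for $\gg\eta J$ integers $|t|\le 2J$, where $\varrho$ and $1/J$ are at most a sufficiently small multiple of $\eta$. Then $\|q\vartheta\|\ll\eta^{-O(1)}\varrho/J$ for some positive integer $q\ll\eta^{-O(1)}$.

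Apply this in $t_1$ and pigeonhole on $q$. We get $\|q(v'+t_2)\theta\|\ll\eta^{-O(1)}/H$ for $\gg\eta^{O(1)}J$ values of $t_2$. A second application, in $t_2$, gives
$$\|q'\theta\|\ll\eta^{-O(1)}/(HJ)\qquad\text{for some }1\le q'\ll\eta^{-O(1)}.$$
Such $\theta$ form a set of measure $\ll\delta^{-O(1)}(HJ)^{-D}$. They contribute $\ll\delta^{-O(1)}\epsilon^2$ to (6). ∎

Now take $J=H^{c_1/2}$, $A=H^2$ and $B=HJ$, with $H\to\infty$. Use Corollary 10 with $s=2$. For $0\ne\alpha\in\mathcal O_K$, put
$$\Lambda_\alpha=\{\beta\in\mathcal O_K:\ell_0(\alpha\beta)=0\}.$$
This is a lattice of rank $2d$ over $\mathbf Z$.

### Step 1: most of the lattices are balanced

Let $\operatorname{Ht}$ be the multiplicative height, relative to $k$, on $\mathbf P(K)\cong\mathbf P^2(k)$. By Schmidt's covolume and duality formulas for heights of subspaces [Schm],
$$\det\Lambda_\alpha\asymp\operatorname{Ht}(\alpha).$$
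We always have $\operatorname{Ht}(\alpha)\ll|\alpha|^d$. For $\alpha\in\mathcal A$, the properties preceding (4) give $\operatorname{Ht}(\alpha)\asymp A^d$.

Note that $h\in\Lambda_\alpha$ if and only if $\alpha\in\Lambda_h$. The lattice $\Lambda_h$ has $2d$ independent vectors of size $O(|h|)$. So if $|h|\le A$, it has $O(A^{2d}/\operatorname{Ht}(h))$ points of size $O(A)$.

There are $O(Y^3)$ points of $\mathbf P^2(k)$ of height at most $Y$ [Scha]. Hence the number of $\alpha\in\mathcal A$ for which $\Lambda_\alpha$ has a nonzero vector of size at most $H/Z$ is
$$\ll\sum_{\substack{[h]\in\mathbf P(K)\\ \operatorname{Ht}(h)\ll(H/Z)^d}}\frac{A^{2d}}{\operatorname{Ht}(h)}\ll A^DZ^{-2d}.$$
By (3), the remaining set $\mathcal A'$ has at least $A^D/Z$ elements.

For $\alpha\in\mathcal A'$, let $h_1$ be a shortest nonzero vector of $\Lambda_\alpha$, and let $h_2$ be a shortest vector outside $kh_1$. The first $d$ successive minima are at least $|h_1|$, and the last $d$ are at least $|h_2|$. Minkowski's second theorem gives
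$$(|h_1||h_2|)^d\ll\det\Lambda_\alpha\le\det(\mathcal O_kh_1+\mathcal O_kh_2)\ll(|h_1||h_2|)^d.$$
This has three consequences.

* We have $|h_1||h_2|\asymp H^2$, so $H/Z\le|h_1|\le|h_2|\ll HZ$.
* There is a positive integer $\Delta$, independent of $\alpha$ and $H$, with $\Delta\Lambda_\alpha\subset\mathcal O_kh_1+\mathcal O_kh_2$.
* By Cramer's rule, $|u||h_1|+|v||h_2|\ll|uh_1+vh_2|$ for $u,v\in k$.

The pair $(h_1,h_2)$ determines the line $k\alpha$. By (4), the map $\alpha\mapsto(h_1,h_2)$ is $O(1)$-to-one.

### Step 2: choice of $\alpha$

Define $f(\beta)=Z^{-1}(\rho_0-R_0^\sharp)(\beta/\Delta)$ on $\Delta\mathcal O_K$, and $f=0$ elsewhere. Then $|f|\le1$ and $\sup|\hat f|\ll Z^{-j}B^D$. For $\alpha\in\mathcal A'$, Step 1 gives
$$\operatorname{Err}(\alpha):=\sum_{\beta\in\Lambda_\alpha}(\rho_0-R_0^\sharp)(\beta)=Z\sum_{|u|,|v|\le JZ^2}f(uh_1+vh_2).$$
Apply Lemma 12 with $HZ^2$ and $JZ^2$ in place of $H$ and $J$. We obtain
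$$\mathbb E_{\alpha\in\mathcal A'}|\operatorname{Err}(\alpha)|^2\ll J^{4d}Z^{20d+3}\big(\delta+\delta^{-O(1)}Z^{-2j}\big).$$
Take $\delta=Z^{-20d-7}$, and take $j$ large in terms of $d$. We can then fix $\alpha\in\mathcal A'$ with
$$\operatorname{Err}(\alpha)\ll J^{2d}Z^{-2}.\tag{7}$$

### Step 3: the main term

Choose a reduced $\mathbf Z$-basis $e_1,\dots,e_{2d}$ of $\Lambda_\alpha$. It satisfies $|e_i|\ll HZ$ and $\prod|e_i|\asymp A^d$. We check the local conditions in turn.

*At infinity.* The point $AB\,N(z_{0,\infty})/\alpha$ lies in $\Lambda_\alpha\otimes\mathbf R$. By (c) and compactness, $\omega_0^\sharp(\beta/B)\gg1$ on a ball of radius $\gg B$ around it. In the coordinates given by the $e_i$, this ball contains a box with sides $\asymp B/|e_i|\gg J/Z$. The box has $\asymp J^{2d}$ lattice points.

*At $S$.* The point $N(z_{0,S})/\alpha$ lies in $N\Omega_0$, because $\alpha\in N(U)$. It is integral and satisfies the equation of $\Lambda_\alpha$, so it lies in the $S$-adic closure of $\Lambda_\alpha$. Thus $N\Omega_0$ contains a coset of $q_0\Lambda_\alpha$ in $\Lambda_\alpha$, where $q_0$ is a fixed integer composed of primes of $S$.

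*Outside $S$.* We claim that no prime $\mathfrak P$ of $K$ outside $S$ contains $\Lambda_\alpha$. Let $\mathfrak p=\mathfrak P\cap\mathcal O_k$. The trace form on $\mathcal O_K/\mathfrak p\mathcal O_K$ is nondegenerate, and $c_0\alpha$ is nonzero there. So the reduction of $\Lambda_\alpha$ is the plane orthogonal to $c_0\alpha$.

If $\mathfrak P$ contained this plane, then $\mathfrak P$ would have degree one over $\mathfrak p$, and $c_0\alpha$ would be divisible by $\mathfrak p\mathfrak P^{-1}$. Then $\mathfrak p^2\mid N_{K/k}\alpha$, which is impossible since $\alpha$ is good. This proves the claim.

Consequently $N_{K/\mathbf Q}$, restricted to $\Lambda_\alpha$, has $h(p)\le D/p$ for $p\notin S$. Lemma 5 gives
$$\sum_{\beta\in\Lambda_\alpha}R_0^\sharp(\beta)\gg J^{2d}(\log B)^{-D}.$$
By (7), the same lower bound holds for $\sum_{\beta\in\Lambda_\alpha}\rho_0(\beta)$.

### Step 4: coprimality

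The integer $N_{K/\mathbf Q}\alpha$ has $O(\log A)$ prime factors $p$, all larger than $Q(A)$. The elements of $\Lambda_\alpha$ of size $O(B)$ lie in a coordinate box with sides $\asymp B/|e_i|$.

For each $\mathfrak P\mid p$, some $e_i$ lies outside $\mathfrak P$, by Step 3. Once the other coordinates are fixed, the condition $\beta\in\mathfrak P$ confines the $i$th coordinate to at most one class modulo $p$. So the $\beta$ whose norm is not coprime to that of $\alpha$ contribute
$$\ll ZJ^{2d}(\log A)\big(Q(A)^{-1}+Z/J\big)$$
to $\sum_{\Lambda_\alpha}\rho_0$. This is smaller than the lower bound of Step 3. The goal is reached in case (C), and the density assertion of Theorem 2 is proved.

## 7. Completion of the proofs

*End of the proof of Theorem 2.* Let $W_c$ be the fibre of $[\lambda:\mu]:W\to\mathbf P^1$ over $c$. Conjecture $\mathrm F_+$ of [HWW, §3] asserts that the sets $W_c(\mathbf A_k)^{\mathscr B}$, for rational points $c\notin M$, have dense union in $W(\mathbf A_k)$. Here $\mathscr B$ is a certain finite group of Brauer classes defined away from the fibres over $M$.

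The points $w\in W(k)$ constructed above have every $z_m$ invertible, so they lie over points $c\notin M$. The adelic point $\tau\cdot w$ agrees with $w$ at the finite places. At each infinite place $v$ it is joined to $w$ by a path in $W_c(k_v)$. By continuity of evaluation and global reciprocity, $\tau\cdot w$ is orthogonal to all of $\operatorname{Br}(W_c)$. These points are dense, so $\mathrm F_+$ holds. ∎

*Proof of Theorem 1.* After a change of coordinate, the non-split locus $M$ lies in $\mathbf A^1_k$. We use the fibration theorem of Harpaz, Wei and Wittenberg [HWW, §4: Theorem 4.1 and its corollary for rationally connected fibres]. It gives a positive answer to the fibration problem provided that $\mathrm F_+$ holds for this set $M$, for all choices of the remaining parameters. Theorem 2 supplies that hypothesis. ∎

*Proof of Corollary 3.* All but finitely many rational fibres satisfy (BM), by Borovoi [Bo, Corollary 2.5]. So Theorem 1 applies.

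For the norm equation, the fibres over points of $\mathbf A^1$ where $P\ne0$ are torsors under a torus, and hence are split. The non-split locus of a smooth compactification is thus contained in the admissible set formed by the zeros of $P$ and $\infty$. Finally, (BM) is a birational invariant of smooth proper rationally connected varieties. ∎

*Proof of Corollary 4.* By Riemann's existence theorem, there is a geometrically connected Galois cover $C\to\mathbf P^1$ with group $G$ over some number field $k_G$. Enlarge $k_G$ so that the branch points are rational and $C(k_G)\neq\emptyset$.

Let $k\supset k_G$, and let $\tilde G\to G$ be surjective with solvable kernel. Embed $\tilde G$ in $\mathrm{SL}_l(k)$ and put $X_0=(C\times\mathrm{SL}_l)/\tilde G$. This is a smooth variety with a rational point, and it maps to $C/G=\mathbf P^1$.

Away from the branch points, the fibres are homogeneous spaces of $\mathrm{SL}_l$ with finite solvable geometric stabilisers. They are split, and their smooth compactifications satisfy (BM) by [De, Theorem 1.1]. By Theorem 1, a smooth compactification $X$ of $X_0$ over $\mathbf P^1$ satisfies (BM).

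The variety $X$ is rationally connected, so $\operatorname{Br}X/\operatorname{Br}k$ is finite. As $X(k)\ne\emptyset$, it follows that $X$ has weak approximation outside a finite set of places. Therefore $X_0(k)$ is not thin [Se, Theorem 3.5.7]. The connected $\tilde G$-torsor $C\times\mathrm{SL}_l\to X_0$ thus has a connected fibre over some rational point. That fibre is a Galois extension of $k$ with group $\tilde G$. ∎
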